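# Simple Lyapunov spectrum for stationary matrix products that are not bilaterally deterministic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The criteria of Guivarc'h–Raugi and Gol'dsheid–Margulis give simplicity of the Lyapunov spectrum for independent random matrices. We prove a criterion for arbitrary stationary ergodic sequences that involves only the conditional law of one finite block given its exterior. It follows that almost every tuple of matrices in a semisimple group has simple spectrum for all ergodic driving processes at once, except possibly the bilaterally deterministic ones. Positive entropy cannot replace this condition. We also prove the pinching and twisting criterion of Bonatti–Viana and Avila–Viana for measures of finite energy, without local product structure.

*AMS classification (2020):* 37H15, 60B20, 60G10, 37D25.

## 1 Introduction

A basic question about products of stationary random matrices is whether their Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ are distinct. For independent factors the answer is algebraic. Furstenberg [13] gave a criterion for $\lambda_1>\lambda_d$. Guivarc'h and Raugi [16] proved that strong irreducibility and proximality imply $\lambda_1>\lambda_2$. Gol'dsheid and Margulis [14] showed that these properties can be checked on the Zariski closure.

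Furstenberg's criterion has a counterpart for every stationary sequence, the invariance principle of Ledrappier [17]. The two simplicity criteria have been extended to Markov chains [15, 21], to measures with a product structure [2, 3, 5, 9, 11], and to systems whose past and future are asymptotically independent [6, 7]. These results require, in some form, that the past and the future can be chosen independently of each other up to null sets. The recent survey [18, §7] points out that the two criteria lack an equally neat generalization. The problem is thus to find a property of a general stationary process that forces simplicity.

We show that it is enough to be able to change a finite block while keeping everything else fixed. More precisely, suppose that, with positive probability, a block can be replaced by several other words, and that the ratios of the corresponding products generate a strongly irreducible and proximal group. Then $\lambda_1>\lambda_2$. No mixing is assumed, and the joint law of the past and the future may be singular with respect to the product of its marginals. For generic matrices, one possible replacement is enough. A multiple exponent then forces the process to be *bilaterally deterministic* in the sense of Ornstein and Weiss [20], meaning that every finite block is a function of its exterior.

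The proof applies the invariance principle twice to a multiple Oseledets space, viewed first as a subspace determined by the past and then as a quotient determined by the future. This yields polynomial equations of bounded degree that hold for every admissible filling of a block. The main difficulty is that replacements are available only at random places, separated by matrices over which we have no control. We show that many replacements can be made together, and a dimension count then removes the influence of the intermediate matrices.

Local modification arguments go back to percolation theory [19]. The dimension count is close to the escape from subvarieties in [12], and the use of a periodic orbit and of hyperplane sections in Section 5 follows [2, 9].

## 2 Framework and main results

### 2.1 Stationary products

Let $\mathcal A$ be a standard Borel space, let $\theta$ be the shift on $\Omega=\mathcal A^{\mathbb Z}$, and let $\mathbb P$ be a shift-invariant ergodic probability. Let $V$ be a Euclidean space of dimension $d\ge2$, with projective space $\mathbf P(V)$. We fix a measurable map $g:\mathcal A\to GL(V)$ such that $\log\|g(\omega_0)^{\pm1}\|$ are integrable. For a word $w=w_0\cdots w_{\ell-1}$ and for $\omega\in\Omega$, set
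$$g(w)=g(w_{\ell-1})\cdots g(w_0),\qquad A^n(\omega)=g(\omega_0\cdots\omega_{n-1}).$$
The Lyapunov exponents of this cocycle, counted with multiplicity, are $\lambda_1\ge\dots\ge\lambda_d$.

For a finite interval $I\subset\mathbb Z$, let $\mathbb P_I(\cdot\mid\omega)$ be the conditional law of $(\omega_i)_{i\in I}$ given $(\omega_i)_{i\notin I}$.

**Definition 1.** The measure $\mathbb P$ is *bilaterally deterministic* if, for every finite interval $I$, the law $\mathbb P_I(\cdot\mid\omega)$ is almost surely a Dirac mass.

**Definition 2.** A probability $\pi$ on $\mathcal A^\ell$ is *tolerated* if there is an event $B$ with $\mathbb P(B)>0$, depending only on the coordinates outside $[0,\ell)$, such that
$$\pi\ll\mathbb P_{[0,\ell)}(\cdot\mid\omega)\qquad\text{for all }\omega\in B.$$
We denote by $T_\pi\subset GL(V)$ the support of the law of $g(w)$ under $\pi$, and by $\Gamma_\pi$ the group generated by $\{st^{-1}:s,t\in T_\pi\}$.

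For a subgroup $\Gamma$ of $GL(V)$ we consider the following assumption.

**(IP)** The Zariski closure of $\Gamma$ in $GL(V)$ is strongly irreducible and contains a proximal element.

Strong irreducibility means that no nonempty finite union of proper nonzero subspaces is invariant. An element is proximal if it has a single eigenvalue of maximal modulus, and this eigenvalue is algebraically simple.

**Theorem 1.** *If $\Gamma_\pi$ satisfies* **(IP)** *for some tolerated $\pi$, then $\lambda_1>\lambda_2$.*

### 2.2 Semisimple groups

Let $G\subset GL(V)$ be the group of real points of a connected semisimple algebraic group, with Cartan projection $\kappa$. When $g$ takes values in $G$, we call the spectrum *simple* if $\lim_n\kappa(A^n)/n$ lies in the open Weyl chamber. For $G=SL_d(\mathbb R)$ this means that $\lambda_1>\dots>\lambda_d$.

**Corollary 1.** *If $g$ takes values in $G$ and $\Gamma_\pi$ is Zariski dense in $G$ for some tolerated $\pi$, then the spectrum is simple.*

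Now let $\mathcal A=\{1,\dots,r\}$ with $r\ge2$, so that $g\in G^r$. We call $g$ *strongly dense* if any two non-commuting elements of the free group on $\mathcal A$, evaluated at $g$, generate a Zariski dense subgroup of $G$. The next fact is a consequence of a theorem of Breuillard, Green, Guralnick and Tao [10], as explained in the appendix.

**Proposition 1.** *Haar almost every $g\in G^r$ is strongly dense.*

Our main result is the following.

**Theorem 2.** *Let $g\in G^r$ be strongly dense. For every ergodic shift-invariant probability $\mathbb P$ on $\{1,\dots,r\}^{\mathbb Z}$, either the spectrum is simple or $\mathbb P$ is bilaterally deterministic.*

The exceptional null set of tuples does not depend on $\mathbb P$. The theorem becomes false if one conditions on the past alone, even under a uniform lower bound that implies positive entropy.

**Proposition 2.** *For each $d\ge2$ there are $r\ge2$, $\varepsilon>0$ and a nonempty open set $\mathcal O\subset SL_d(\mathbb R)^r$ with the following property. For every $g\in\mathcal O$ there is an ergodic $\mathbb P$ such that $\lambda_1=\dots=\lambda_d=0$ and*
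$$\mathbb P(\omega_0=a\mid\omega_i,\ i<0)\ge\varepsilon\quad\text{a.s., for every letter }a.$$

**Remark 1.** Bilateral determinism is necessary for a multiple exponent in Theorem 2, but we do not claim that it is sufficient. We also do not decide whether, for each fixed process of positive entropy, the spectrum is simple outside a null set of tuples that depends on the process.

### 2.3 Cocycles with holonomies

Let $\Sigma\subset\{1,\dots,r\}^{\mathbb Z}$ be a topologically mixing subshift defined by a transition matrix. The stable set $W^s(x)$ consists of the points that agree with $x$ at all sufficiently large times, and $W^s_{loc}(x)$ of those that agree with $x$ at all times $n\ge0$. The sets $W^u(x)$ and $W^u_{loc}(x)$ are defined likewise, with sufficiently negative times and with times $n<0$. Set $[x]=W^s(x)\cap W^u(x)$.

Let $A:\Sigma\to GL_d(\mathbb R)$ be continuous, and let $(A^n)_{n\in\mathbb Z}$ be the cocycle it generates. As in [2], we say that $A$ *admits holonomies* if the limits
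$$H^s_{x,y}=\lim_{n\to+\infty}A^n(y)^{-1}A^n(x),\qquad H^u_{x,y}=\lim_{n\to-\infty}A^n(y)^{-1}A^n(x)$$
exist and are continuous in $(x,y)$, for $y\in W^s_{loc}(x)$ and $y\in W^u_{loc}(x)$ respectively. Fiber-bunched Hölder cocycles have this property. The limits then exist on the global stable and unstable sets, and both families satisfy
$$H_{y,z}H_{x,y}=H_{x,z},\qquad H_{\theta x,\theta y}A(x)=A(y)H_{x,y}.\tag{1}$$
For each fixed $t$, the map $H^s$ is continuous on the pairs that agree after time $t$, and $H^u$ on the pairs that agree before time $t$.

Our assumptions on the cocycle and on the measure are the following.

**(PT)** There are a point $p$ of period $q$ and a point $z\in[p]$ such that:

- the eigenvalues of $M=A^q(p)$ have distinct moduli;
- the map $\psi=H^s_{z,p}H^u_{p,z}$ satisfies $\psi E\cap F=\{0\}$ for all $M$-invariant subspaces $E,F$ with $\dim E+\dim F=d$.

**(FE)** For every finite interval $I$ and almost every $\omega$, the law $\mathbb P_I(\cdot\mid\omega)$ charges every word whose insertion in $I$ gives a point of $\Sigma$.

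Assumption **(PT)** is the pinching and twisting condition of [2]. The transition map used there differs from $\psi$ by a power of $M$, which does not affect the condition. Assumption **(FE)** is called finite energy.

**Theorem 3.** *Assume that $A$ admits holonomies and satisfies* **(PT)**. *Then $\lambda_1>\dots>\lambda_d$ for every ergodic probability $\mathbb P$ on $\Sigma$ that satisfies* **(FE)**.

**Remark 2.** In [2, 9] the measure is fully supported and locally equivalent to the product of the laws of its past and its future, with further conditions on the density. We check in Section 6 that **(FE)** is strictly weaker. On the other hand, [2] allows complex matrices and countably many symbols, which Theorem 3 does not treat.

Section 3 establishes the relation between the past and the future that a multiple exponent would impose. We exclude this relation for matrix products in Section 4 and for cocycles with holonomies in Section 5. Section 6 contains examples and the proof of Proposition 2. Throughout, the image of a measure $m$ under a linear isomorphism $h$ is written $hm$.

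## 3 The top Oseledets space seen from the past and from the future

Set $\mathcal F^+=\sigma(\omega_n:n\ge0)$ and $\mathcal F^-=\sigma(\omega_n:n<0)$. In this section $A:\Omega\to GL(V)$ is any measurable map with $\log\|A^{\pm1}\|$ integrable. By Oseledets' theorem, almost surely $V=U(\omega)\oplus S(\omega)$, where
$$U(\omega)=\Big\{v:\limsup_{n\to\infty}\tfrac1n\log|A^{-n}(\omega)v|\le-\lambda_1\Big\},\qquad S(\omega)=\Big\{v:\limsup_{n\to\infty}\tfrac1n\log|A^{n}(\omega)v|<\lambda_1\Big\}.\tag{2}$$
The dimension of $U$ is the multiplicity of $\lambda_1$.

A measurable family $(m_\omega)$ of probabilities on $\mathbf P(V)$ is *equivariant* if $A(\omega)m_\omega=m_{\theta\omega}$ almost surely. Every nonempty equivariant random compact subset of $\mathbf P(V)$ carries such a family. This is the Krylov–Bogoliubov theorem for random systems [1, §§1.5–1.6], in which the family is obtained as a limit point of occupation measures.

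We use the following result of Ledrappier [17]; see also [4].

**Invariance principle.** *Let $\tau$ be an invertible measure-preserving map of a Lebesgue probability space. Let $\mathcal B$ be a sub-$\sigma$-algebra with $\tau^{-1}\mathcal B\subset\mathcal B$ whose translates generate the full $\sigma$-algebra. Let $C$ be a $\mathcal B$-measurable map into $GL_k(\mathbb R)$, with $\log\|C^{\pm1}\|$ integrable, whose Lyapunov exponents over $\tau$ all coincide. Then every equivariant family of probabilities on $\mathbf P(\mathbb R^k)$ is $\mathcal B$-measurable up to null sets.*

**Proposition 3.** *Suppose that there are measurable maps $C^\pm:\Omega\to GL(V)$, bounded together with their inverses, such that*
$$C^+(\theta\omega)A(\omega)C^+(\omega)^{-1}\quad\text{and}\quad C^-(\theta^{-1}\omega)A(\theta^{-1}\omega)^{-1}C^-(\omega)^{-1}$$
*are respectively $\mathcal F^+$- and $\mathcal F^-$-measurable. Let $(m^-_\omega)$ be an equivariant family carried by $\mathbf P(U(\omega))$, and let $m^+_\omega$ be its image in $\mathbf P(V/S(\omega))$. Then, up to null sets:*

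*(i) the image of $(U(\omega),m^-_\omega)$ under $C^-(\omega)$ is $\mathcal F^-$-measurable;*

*(ii) the image of $(S(\omega),m^+_\omega)$ under $C^+(\omega)$ is $\mathcal F^+$-measurable.*

*Proof.* (i) After conjugating, we may assume that $C^-$ is the identity. By (2), $U$ is $\mathcal F^-$-measurable, so it has an $\mathcal F^-$-measurable orthonormal basis. In these bases, the maps
$$A(\theta^{-1}\omega)^{-1}:U(\omega)\to U(\theta^{-1}\omega)$$
form an $\mathcal F^-$-measurable, log-integrable cocycle over $\theta^{-1}$. All its exponents equal $-\lambda_1$, so the invariance principle applies to $m^-$.

(ii) We may likewise assume that $C^+$ is the identity, so that $S$ is $\mathcal F^+$-measurable. In $\mathcal F^+$-measurable orthonormal bases of $V/S$, the quotient cocycle is $\mathcal F^+$-measurable and log-integrable. All its exponents equal $\lambda_1$, and $m^+$ is equivariant under it. The invariance principle applies again. ∎

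For the products of Section 2.1 we can take $C^\pm=\mathrm{Id}$.

For a cocycle with holonomies, choose measurably $x^+\in W^s_{loc}(x)$ as a function of $(x_n)_{n\ge0}$, and $x^-\in W^u_{loc}(x)$ as a function of $(x_n)_{n<0}$. Then take $C^+(x)=H^s_{x,x^+}$ and $C^-(x)=H^u_{x,x^-}$. By (1),
$$C^+(\theta x)A(x)C^+(x)^{-1}=H^s_{\theta(x^+),(\theta x)^+}A(x^+),$$
which is $\mathcal F^+$-measurable. The computation for $C^-$ is symmetric.

## 4 Products of stationary matrices

### 4.1 Technical lemmas

In this section, polynomials are functions on $\mathrm{End}(V)$.

Let $m$ be a probability on a projective space. Let $s(m)$ be the least dimension of a subspace $W$ with $m(\mathbf P(W))>0$. Distinct subspaces of dimension $s(m)$ intersect in a null set, so their masses sum to at most one and have a maximum $\alpha(m)>0$. Set
$$D(m)=\max\{2,\lfloor1/\alpha(m)\rfloor\}.$$
This integer is invariant under linear isomorphisms. It is a Borel function of $m$, because the largest mass of a subspace of given dimension is upper semicontinuous in $m$.

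**Lemma 1.** *Let $U,S\subset V$ satisfy $\dim U=\operatorname{codim}S=k\ge2$. Let $m^-$ and $m^+$ be probabilities on $\mathbf P(U)$ and $\mathbf P(V/S)$. For $h\in\mathrm{End}(V)$, let $\bar h:U\to V/S$ be the induced map, and set*
$$\mathcal C=\{h\in GL(V):\ \bar h\text{ is bijective and }\bar h\,m^-=m^+\}.$$
*If $\Gamma$ satisfies* **(IP)** *and $b_1,b_2\in GL(V)$, then some polynomial of degree at most $D(m^-)$ vanishes on $\mathcal C$ but not identically on $b_1\Gamma b_2$.*

*Proof.* We may assume that $\mathcal C\neq\emptyset$ and that $\Gamma$ is Zariski closed. Then $m^-$ and $m^+$ have the same invariants $s$ and $\alpha$.

*Case $s<k$.* Let $\mathcal W^\pm$ be the set of $s$-dimensional subspaces of $m^\pm$-mass $\alpha$. Each of these sets has at most $1/\alpha$ elements, and $\bar h\mathcal W^-=\mathcal W^+$ for $h\in\mathcal C$. Fix a vector $u\ne0$ in a member of $\mathcal W^-$. For each $W\in\mathcal W^+$, choose a nonzero linear form $f_W$ on $V$ that vanishes on the preimage of $W$. Then
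$$R(h)=\prod_{W\in\mathcal W^+}f_W(hu)$$
vanishes on $\mathcal C$. If it vanished on $b_1\Gamma b_2$, the orbit $\Gamma b_2u$ would lie in a finite union of hyperplanes. The smallest finite union of subspaces containing this orbit is $\Gamma$-invariant, so this would contradict strong irreducibility.

*Case $s=k$.* Here $m^-$ charges no proper subspace. By Furstenberg's lemma [22, §3.2], its stabilizer in $PGL(U)$ is compact, and so preserves a Euclidean norm up to scalars. Transport this norm to $V/S$ by one element of $\mathcal C$. Then $\bar h$ is a similarity for every $h\in\mathcal C$.

Let $\gamma\in\Gamma$ be proximal, with dominant eigenvalue $\rho$. Then $\rho^{-n}\gamma^n$ converges to a rank one map $x\mapsto f(x)v$. By irreducibility, there are $\gamma_1,\gamma_2\in\Gamma$ such that $b_1\gamma_1v\notin S$ and the form $\varphi=f\circ\gamma_2b_2$ is nonzero on $U$. Since $k\ge2$, there are unit vectors $u_1,u_2\in U$ with $\varphi(u_1)\ne0$ and $\varphi(u_2)=0$. The quadratic form
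$$R(h)=|\bar hu_1|^2-|\bar hu_2|^2$$
vanishes on $\mathcal C$, whereas
$$\rho^{-2n}R(b_1\gamma_1\gamma^n\gamma_2b_2)\longrightarrow\varphi(u_1)^2\,|b_1\gamma_1v+S|^2>0.\qquad∎$$

The next lemma passes from a set of matrices to the group generated by its ratios, whatever matrices are inserted between the factors.

**Lemma 2.** *Let $T\subset GL(V)$ be nonempty, and let $\Gamma$ be generated by $\{st^{-1}:s,t\in T\}$. Let $N$ be the dimension of the space of polynomials of degree at most $D$. For all $h_0,\dots,h_N\in GL(V)$ there are $b_1,b_2\in GL(V)$ such that every polynomial of degree at most $D$ vanishing on $h_NTh_{N-1}\cdots h_1Th_0$ also vanishes on $b_1\Gamma b_2$.*

*Proof.* For $X\subset GL(V)$, let $I(X)$ be the space of polynomials of degree at most $D$ that vanish on $X$. Let $X^\sharp$ be their common zero set in $GL(V)$. For $h\in GL(V)$ we have $\dim I(hX)=\dim I(X)$ and $(hX)^\sharp=hX^\sharp$.

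Set $X_0=\{h_0\}$ and $X_j=h_jTX_{j-1}$. For every $t\in T$, we have $I(TX_{j-1})\subset I(tX_{j-1})$. Hence $\dim I(X_j)$ is nonincreasing in $j$. As $\dim I(X_0)=N-1$, there is $j\in\{1,\dots,N\}$ with $\dim I(X_j)=\dim I(X_{j-1})$.

For this $j$ all the above inclusions are equalities, so
$$Y:=(TX_{j-1})^\sharp=tX_{j-1}^\sharp\qquad\text{for every }t\in T.$$
Thus $st^{-1}Y=Y$ for $s,t\in T$, and $Y\supset\Gamma b_2$ for any $b_2\in Y$. Fixing an element of $T$ in each of the last $N-j$ factors gives $b_1$ with $X_N\supset b_1TX_{j-1}$. Therefore $X_N^\sharp\supset b_1Y\supset b_1\Gamma b_2$. ∎

**Lemma 3.** *Let $\pi$ be a probability on $\mathcal A^\ell$, and let $w^1,\dots,w^N$ be independent with law $\pi$. For each $D$ there is $\varepsilon>0$ with the following property. For all $h_0,\dots,h_N\in GL(V)$ and every polynomial $R$ of degree at most $D$, if*
$$R\big(h_Ng(w^N)h_{N-1}\cdots h_1g(w^1)h_0\big)=0$$
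*with probability at least $1-\varepsilon$, then $R$ vanishes on $h_NT_\pi h_{N-1}\cdots h_1T_\pi h_0$.*

*Proof.* Consider the random variables that are polynomials of degree at most $ND$ in the entries of $g(w^1),\dots,g(w^N)$. Modulo almost sure equality, they form a finite-dimensional space $\mathcal E$, which does not depend on the $h_j$. Fix a norm on $\mathcal E$.

Suppose that unit vectors $F_n\in\mathcal E$ vanish with probability tending to one. A subsequence converges in $\mathcal E$, hence almost surely, to a unit vector. But $F_n\to0$ in probability, a contradiction. So there is $\varepsilon>0$ such that an element of $\mathcal E$ that vanishes with probability at least $1-\varepsilon$ vanishes almost surely. By continuity, the corresponding polynomial vanishes on the support $T_\pi\times\dots\times T_\pi$. ∎

Changing one block may affect which replacements are possible elsewhere. We now show that this is unlikely when the blocks are far apart.

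Let $\pi$ be a tolerated law on $\mathcal A^\ell$. On a space with probability $\Pr$, let $\omega$ have law $\mathbb P$ and let $w^1,w^2,\dots$ have law $\pi$, all independently. Given times $0\le t_1<t_2<\cdots$ with $t_j+\ell\le t_{j+1}$, let $\omega^j$ be obtained from $\omega=\omega^0$ by writing $w^i$ on $[t_i,t_i+\ell)$ for each $i\le j$.

**Lemma 4.** *For all $N\ge1$ and $\varepsilon>0$ there are times $t_1,\dots,t_N$, an event $E\in\sigma(\omega)$ with $\Pr(E)>0$, and an event $E'\subset E$ in $\sigma(\omega,w^1,\dots,w^N)$ such that*
$$\Pr(E\setminus E')\le\varepsilon\Pr(E)\qquad\text{and}\qquad\Pr(E',\ \omega^N\in\cdot\,)\ll\mathbb P.$$

*Proof.* Let $B$ be as in Definition 2, and set $\beta=\mathbb P(B)$ and $B_t=\theta^{-t}B$. We choose the times successively and define
$$E_j=\{\omega\in B_{t_i}\text{ for }i\le j\},\qquad E'_j=E_j\cap\{\omega^{i-1}\in B_{t_i}\text{ for }i\le j\},\qquad Q_j=\Pr(E'_j,\ \omega^j\in\cdot\,).$$

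Let $K_t$ be the Markov kernel that overwrites $[t,t+\ell)$ by an independent word of law $\pi$. Definition 2 gives $(\mathbf 1_{B_t}\mathbb P)K_t\ll\mathbb P$. Since $Q_0=\mathbb P$ and $Q_j\le(\mathbf 1_{B_{t_j}}Q_{j-1})K_{t_j}$, induction gives $Q_j\ll\mathbb P$ for any choice of the times.

Suppose that $t_1,\dots,t_{j-1}$ have been chosen, and set
$$e_j(t)=\Pr\big(E'_{j-1},\ \omega\in B_t,\ \omega^{j-1}\notin B_t\big).$$
Given $\delta>0$, choose an event $\tilde B$ depending on finitely many coordinates with $\mathbb P(B\triangle\tilde B)\le\delta$. For large $t$, the event $\theta^{-t}\tilde B$ does not involve the blocks already modified. Hence
$$e_j(t)\le\delta+Q_{j-1}\big(\theta^{-t}(B\triangle\tilde B)\big).$$
Since $Q_{j-1}\ll\mathbb P$, the right side tends to zero with $\delta$, uniformly in $t$. Thus $e_j(t)\to0$ as $t\to\infty$.

By ergodicity, the Cesàro limit in $t$ of $\Pr(E_{j-1},\ \omega\in B_t)$ is $\beta\Pr(E_{j-1})$. We can therefore choose $t_j$, as large as we wish, with
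$$\Pr(E_j)\ge\tfrac\beta2\Pr(E_{j-1})\qquad\text{and}\qquad e_j(t_j)\le\tfrac\varepsilon N\big(\tfrac\beta2\big)^N.$$
Then $\Pr(E_N\setminus E'_N)\le\sum_je_j(t_j)\le\varepsilon\Pr(E_N)$. Take $E=E_N$ and $E'=E'_N$. ∎

### 4.2 Proof of Theorem 1 and Corollary 1

Assume that $\lambda_1=\lambda_2$, so that $\dim U\ge2$.

*Step 1: a constraint determined by the exterior of a block.* Choose an equivariant family $m^-$ carried by $\mathbf P(U)$. By Proposition 3, we may take everywhere defined versions such that $(U,m^-)$ is a function of $(\omega_i)_{i<0}$ and $(S,m^+)$ is a function of $(\omega_i)_{i\ge0}$.

Let $\mathcal C_n(\omega)$ be the set that Lemma 1 associates with $(U(\omega),m^-_\omega)$ and $(S(\theta^n\omega),m^+_{\theta^n\omega})$. It depends only on the coordinates outside $[0,n)$. By ergodicity and equivariance, there are an integer $D$ and a set $\Omega_0$ of full measure such that
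$$D(m^-_\omega)=D\quad\text{and}\quad A^n(\omega)\in\mathcal C_n(\omega)\qquad\text{for all }\omega\in\Omega_0,\ n\ge1.\tag{3}$$

*Step 2: many fillings satisfy the same constraint.* Take $N$ from Lemma 2, then $\varepsilon$ from Lemma 3, and then the times and events from Lemma 4. Set $n=t_N+\ell$. On $E'$ we have $\omega^N\in\Omega_0$ almost surely. By Fubini's theorem, we can therefore fix $\omega\in\Omega_0$ such that $\omega^N\in\Omega_0$ with probability at least $1-\varepsilon$ over $w^1,\dots,w^N$.

For this $\omega$ we have $\mathcal C_n(\omega^N)=\mathcal C_n(\omega)$. By (3), with probability at least $1-\varepsilon$,
$$A^n(\omega^N)=h_Ng(w^N)h_{N-1}\cdots h_1g(w^1)h_0\in\mathcal C_n(\omega).\tag{4}$$
Here $h_0,\dots,h_N$ are the products over the unmodified stretches of $\omega$, so they do not depend on the $w^j$.

*Step 3: conclusion.* Lemma 2, applied to $T_\pi$ and these $h_j$, gives $b_1$ and $b_2$. Lemma 1 gives a polynomial $R$ of degree at most $D$ that vanishes on $\mathcal C_n(\omega)$ but not on all of $b_1\Gamma_\pi b_2$. By (4) and Lemma 3, $R$ vanishes on $h_NT_\pi\cdots T_\pi h_0$. By the choice of $b_1$ and $b_2$, it then vanishes on $b_1\Gamma_\pi b_2$. This contradiction proves Theorem 1.

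To prove Corollary 1, recall that for each simple restricted root $\chi$ there is an irreducible proximal algebraic representation $\rho_\chi$ of $G$ with the following property. For a suitable Euclidean norm, the ratio of the two largest singular values of $\rho_\chi(h)$ is $e^{\chi(\kappa(h))}$ [8, Chapter 6]. For $SL_d(\mathbb R)$ these representations are the exterior powers.

Since $G$ is Zariski connected, $\rho_\chi$ is strongly irreducible. So $\rho_\chi(\Gamma_\pi)$ satisfies **(IP)**. Theorem 1, applied to $\rho_\chi\circ g$, gives $\chi(\lim\kappa(A^n)/n)>0$ for every simple root $\chi$. ∎

### 4.3 Proof of Theorem 2

Assume that $\mathbb P$ is not bilaterally deterministic. As the alphabet is finite, there are distinct words $u,v$ of the same length $\ell$ such that $\pi=\frac12(\delta_u+\delta_v)$ is tolerated.

Apply Lemma 4 with $N=2$ and $\varepsilon=1/5$. The pair $(w^1,w^2)$ takes four equally likely values. Hence, for $\omega$ in a set $E''$ of positive measure, $E'$ holds for all four values. After shrinking $E''$, we may assume that the word $w$ between the two blocks is the same for all $\omega\in E''$.

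Let $I=[t_1,t_2+\ell)$. Writing any one of the words
$$uwu,\qquad uwv,\qquad vwu,\qquad vwv$$
on $I$ maps $\mathbf 1_{E''}\mathbb P$ to a measure that is absolutely continuous with respect to $\mathbb P$. The set of sequences whose own word on $I$ has conditional probability zero is $\mathbb P$-null. So $\mathbb P_I(\cdot\mid\omega)$ charges all four words for almost every $\omega\in E''$. By stationarity, the uniform law $\pi'$ on these words is tolerated.

For a word $x=x_0\cdots x_{n-1}$, let $\hat x=x_{n-1}\cdots x_0$ be the corresponding element of the free group. The group $\Gamma_{\pi'}$ contains the values at $g$ of
$$\widehat{uwv}\,\big(\widehat{uwu}\big)^{-1}=\hat v\hat u^{-1}=:\eta\qquad\text{and}\qquad\widehat{vwu}\,\big(\widehat{uwu}\big)^{-1}=\zeta\eta\zeta^{-1},\quad\text{where }\zeta=\hat u\hat w.$$

These two elements do not commute. Indeed, $\eta\ne1$, so its centralizer is a maximal cyclic subgroup $Z$. Such subgroups of a free group are malnormal, so $\zeta\eta\zeta^{-1}\in Z$ would imply $\zeta\in Z$. The homomorphism to $\mathbb Z$ that sends each letter to $1$ vanishes on $\eta$, and hence on $Z$. But its value at $\zeta$ is at least $\ell$.

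By strong density, $\Gamma_{\pi'}$ is Zariski dense in $G$. Corollary 1 completes the proof. ∎

## 5 Cocycles with holonomies

We prove Theorem 3 by contradiction, assuming that $\lambda_k=\lambda_{k+1}$ for some $k<d$. We identify the Grassmannian $\mathrm{Gr}_k$ of $k$-planes with a subset of $\mathbf P(\Lambda^k\mathbb R^d)$, and write $\hat F$ for a Plücker vector of a subspace $F$. Matrices act on exterior powers without change of notation. The spaces $U$ and $S$ now refer to the cocycle $\Lambda^kA$.

### 5.1 Two facts on Grassmannians

At an Oseledets regular point, write $\mathbb R^d=V_1\oplus V_2\oplus V_3$, according to whether the exponents are larger than, equal to, or smaller than $\lambda_k$. Let $k_-=\dim V_1$ and $k_+=\dim(V_1\oplus V_2)$, so that $k_-<k<k_+$. Then
$$U=\Lambda^{k_-}V_1\wedge\Lambda^{k-k_-}V_2,$$
and $S$ is the sum of the other spaces $\Lambda^iV_1\wedge\Lambda^jV_2\wedge\Lambda^lV_3$ with $i+j+l=k$. In particular, $\mathbf P(U)\cap\mathrm{Gr}_k$ is nonempty.

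**Lemma 5.** *For every $k$-plane $F$ there is a $(d-k)$-plane $Z$ such that $F'\cap Z\ne\{0\}$ for every $k$-plane $F'$ with $\hat F'\in S+\mathbb R\hat F$.*

*Proof.* Since $k>k_-$, there is a nonzero $x\in F\cap(V_2\oplus V_3)$. Since $k<k_+$, there is a $(d-k)$-plane $Z$ with
$$V_3+\mathbb Rx\subset Z\subset V_2\oplus V_3.$$
The linear map $\xi\mapsto\xi\wedge\hat Z$ vanishes on $\Lambda^iV_1\wedge\Lambda^jV_2\wedge\Lambda^lV_3$ unless $i=k_-$ and $l=0$. So it vanishes on $S$. It also vanishes on $\hat F$, because $x\in F\cap Z$. Hence $\hat F'\wedge\hat Z=0$. ∎

Let $e_1,\dots,e_d$ be eigenvectors of $M$, ordered by decreasing modulus of the eigenvalues. Set
$$E_+=\operatorname{span}(e_1,\dots,e_k),\qquad E_-=\operatorname{span}(e_{k+1},\dots,e_d).$$

**Lemma 6.** *For every subspace $F$, the sequences $M^jF$ and $M^{-j}F$ converge to $M$-invariant subspaces as $j\to\infty$. Moreover, $M^jF\to E_+$ locally uniformly on the set of $k$-planes transverse to $E_-$.*

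*Proof.* Take a basis of $F$ in echelon form with respect to $(e_i)$. Under $M^j$, the lines spanned by its vectors converge to distinct eigenlines. Reversing the order of the $e_i$ treats $M^{-j}$. A $k$-plane transverse to $E_-$ is the graph of a linear map $E_+\to E_-$, and $M$ acts on such maps linearly with spectral radius less than one. ∎

### 5.2 Proof of Theorem 3

*Step 1: reduction to one homoclinic class.* Choose an equivariant family $m^-$ carried by $\mathbf P(U)\cap\mathrm{Gr}_k$. By Proposition 3 and (1), there is a shift-invariant set $\Omega_1$ of full measure, consisting of regular points at which equivariance holds, with the following properties for $x,y\in\Omega_1$:

- if $y\in W^u(x)$, then $H^u_{x,y}$ maps $(U(x),m^-_x)$ to $(U(y),m^-_y)$;
- if $y\in W^s(x)$, then $H^s_{x,y}$ maps $(S(x),m^+_x)$ to $(S(y),m^+_y)$.

Proposition 3 gives this on local stable and unstable sets, and equivariance extends it to the global ones.

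By **(FE)**, each of the countably many finite modifications preserves null sets. So we can fix $\omega$ with $[\omega]\subset\Omega_1$. Write $S=S(\omega)$ and $m^\pm=m^\pm_\omega$, and let $\mathrm{pr}$ be the projection from $\mathbf P(\Lambda^k\mathbb R^d)\setminus\mathbf P(S)$ onto $\mathbf P(\Lambda^k\mathbb R^d/S)$. For every $\omega'\in[\omega]$, the measure $H^s_{\omega',\omega}H^u_{\omega,\omega'}m^-$ does not charge $\mathbf P(S)$, and
$$\mathrm{pr}_*\big(H^s_{\omega',\omega}H^u_{\omega,\omega'}m^-\big)=m^+.\tag{5}$$
The rest of the proof is deterministic.

*Step 2: creation of an atom.* We construct points $x^n\in W^u(\omega)$ such that, along a subsequence,
$$x^n\to p,\qquad H^u_{\omega,x^n}m^-\to\nu,\qquad c:=\nu(\{E_+\})>0.\tag{6}$$

Since $\Sigma$ is mixing, there are points $y^n\in W^u(\theta^{-qn}\omega)\cap W^s_{loc}(p)$. Set $\mu_n=H^u_{\theta^{-qn}\omega,y^n}m^-_{\theta^{-qn}\omega}$. By compactness, along a subsequence $y^n\to y^\infty\in W^s_{loc}(p)$ and $\mu_n\to\mu$, where $\mu$ is a probability on $\mathrm{Gr}_k$.

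For $y\in W^s_{loc}(p)$ and large $j$, let $y^{(j)}\in\Sigma$ have coordinates $y_i$ for $i<0$ and $z_{i-qj}$ for $i\ge0$. This inserts the excursion of $z$ into $y$ around time $qj$. The matrix
$$L_j(y)=H^s_{y^{(j)},p}H^u_{y,y^{(j)}}$$
is continuous in $y$. By (1),
$$L_j(y)=M^{-j}\psi'_jM^jH^s_{y,p},\qquad\text{where}\quad\psi'_j=H^s_{\theta^{qj}y^{(j)},p}\,H^u_{\theta^{qj}y,\theta^{qj}y^{(j)}}\,H^s_{p,\theta^{qj}y}.$$
As $j\to\infty$, we have $\theta^{qj}y\to p$ and $\theta^{qj}y^{(j)}\to z$. Each pair of points in $\psi'_j$ agrees on a half-line that does not depend on $j$. Hence $\psi'_j\to\psi$.

Take $y=y^\infty$ and fix $F\in\operatorname{supp}\mu$. By Lemma 6 and **(PT)**, the plane $\psi'_jM^jH^s_{y^\infty,p}F$ is transverse to $E_-$ for large $j$. So is $L_j(y^\infty)F$, because $E_-$ is $M$-invariant. Fix such a $j$. The measures $\mu'_n=L_j(y^n)\mu_n$ converge to $\mu'=L_j(y^\infty)\mu$. This limit charges an open set $O$ whose closure consists of planes transverse to $E_-$.

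Set $x^n=\theta^{qn}\big((y^n)^{(j)}\big)$. Then $x^n\in W^u(\omega)$ and $x^n\to p$, and $x^n\in W^s_{loc}(p)$ for large $n$. By (1) and equivariance,
$$H^u_{\omega,x^n}m^-=H^s_{p,x^n}M^n\mu'_n.$$
Here $H^s_{p,x^n}\to\mathrm{Id}$, and $M^nO$ shrinks to $E_+$ by Lemma 6. Every limit point of these measures therefore gives mass at least $\mu'(O)>0$ to $E_+$. This proves (6).

*Step 3: transport of the atom.* For $y\in W^u(p)\cap W^s(\omega)$, set
$$F(y)=H^s_{y,\omega}H^u_{p,y}E_+.$$
We claim that
$$F(y)\in\mathbf P(S)\qquad\text{or}\qquad m^+\big(\{\mathrm{pr}\,F(y)\}\big)\ge c.\tag{7}$$

Choose $t$ such that $y_i=p_i$ for $i\le t$. For large $n$ we have $x^n_t=y_t$. So the sequence $\omega^n$ that equals $x^n$ up to time $t$ and $y$ from time $t$ on belongs to $\Sigma$. It lies in $[\omega]$ and converges to $y$. By (6) and the continuity of the holonomies,
$$H^s_{\omega^n,\omega}H^u_{\omega,\omega^n}m^-=H^s_{\omega^n,\omega}H^u_{x^n,\omega^n}\big(H^u_{\omega,x^n}m^-\big)\longrightarrow H^s_{y,\omega}H^u_{p,y}\nu.$$
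The limit has an atom of mass $c$ at $F(y)$.

Suppose that $F(y)\notin\mathbf P(S)$, and let $O'$ be an open neighbourhood of $\mathrm{pr}\,F(y)$. Then $\mathrm{pr}^{-1}(O')$ is open and contains $F(y)$. The portmanteau theorem and (5) give $m^+(O')\ge c$. Shrinking $O'$ proves (7).

The measure $m^+$ has finitely many atoms of mass at least $c$. By (7) and Lemma 5, there are therefore finitely many $(d-k)$-planes $Z_1,\dots,Z_l$ such that
$$\text{every }F(y)\text{ meets some }Z_i\text{ nontrivially.}\tag{8}$$

*Step 4: conclusion.* The set $W^u(p)\cap W^s(\omega)$ is nonempty by mixing. Fix $y$ in it, and choose $t$ as in Step 3. For large $j$, let $y_{(j)}$ have coordinates $z_{i+qj}$ for $i\le t$ and $y_i$ for $i>t$. This point also belongs to $W^u(p)\cap W^s(\omega)$. With $J=H^s_{y,\omega}H^u_{p,y}$, the relations (1) give
$$H^s_{y_{(j)},\omega}H^u_{p,y_{(j)}}=JM^j\psi_jM^{-j},\qquad\text{where}\quad\psi_j=H^u_{\theta^{-qj}y,p}\,H^s_{\theta^{-qj}y_{(j)},\theta^{-qj}y}\,H^u_{p,\theta^{-qj}y_{(j)}}.$$
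Since $\theta^{-qj}y\to p$ and $\theta^{-qj}y_{(j)}\to z$, we get $\psi_j\to\psi$ as in Step 2. Moreover,
$$F(y_{(j)})=JM^j\psi_jE_+.$$

By Lemma 6, each $M^{-j}J^{-1}Z_i$ converges to an $M$-invariant $(d-k)$-plane. By **(PT)**, this plane is transverse to $\psi E_+$. For large $j$, the plane $F(y_{(j)})$ is thus transverse to all the $Z_i$. This contradicts (8) and proves Theorem 3. ∎

## 6 Examples

### 6.1 Comparison with earlier assumptions

*Independent matrices.* Corollary 1 contains the Gol'dsheid–Margulis theorem for semisimple groups. Suppose that $\pi^{\otimes\ell}$ is tolerated for every $\ell$, as it is when $\mathbb P=\pi^{\otimes\mathbb Z}$. Suppose also that $T_\pi$ generates a Zariski dense subgroup of $G$. We check that $\Gamma_\ell=\Gamma_{\pi^{\otimes\ell}}$ is Zariski dense for large $\ell$.

These groups increase with $\ell$, and $t\Gamma_\ell t^{-1}\subset\Gamma_{\ell+1}$ for $t\in T_\pi$. The Zariski closure of their union is therefore normal in $G$. All elements of $T_\pi$ have the same image in the quotient, which is thus abelian, and hence trivial. Likewise, the identity component of the closure of $\Gamma_\ell$ is, for large $\ell$, a fixed normal subgroup $G_1$. So $G/G_1$ contains a Zariski dense increasing union of finite groups. By Jordan's theorem, there is $n\ge1$ such that all $n$-th powers in $G/G_1$ commute. A connected semisimple group with this property is trivial, so $G_1=G$.

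*Product structure.* Suppose that $\mathbb P$ is fully supported on $\Sigma$. Suppose also that, given $\omega_0=a$, it is equivalent to the product $\mathbb P^-_a\otimes\mathbb P^+_a$ of the laws of the past and of the future. Apply this at times $0$ and $n$. Given an admissible word $w_0\cdots w_n$, the law of its exterior is then equivalent to $\mathbb P^-_{w_0}\otimes\mathbb P^+_{w_n}$. This measure class does not depend on the inner letters, so **(FE)** holds.

The converse fails. Take $x$ uniform on $\mathbb R/\mathbb Z$ and $\vartheta$ irrational. Flip each term of the sequence $\mathbf 1_{[0,1/2)}(x+n\vartheta)$ independently with probability $\varepsilon\in(0,\frac12)$. The resulting process is ergodic and satisfies **(FE)**. The averages of $\omega_ne^{-2\pi in\vartheta}$ over either half-line converge to a fixed nonzero multiple of $e^{2\pi ix}$. So the past and the future each determine $x$, and their joint law is singular with respect to the product.

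*Long-range interactions.* On a full shift, every ergodic Gibbs measure of an absolutely summable interaction satisfies **(FE)**, by the Dobrushin–Lanford–Ruelle equations. Theorem 3 thus applies at all temperatures, including in the presence of a phase transition.

*Sparse randomness.* Take any ergodic sequence of letters and blanks in which blanks have positive density. Fill each blank with one of two given letters, using independent fair coins. The resulting process is ergodic and is not bilaterally deterministic. It need not satisfy **(FE)** or be weakly mixing, and its entropy can be arbitrarily small. Theorem 2 gives simplicity for every strongly dense tuple.

### 6.2 Proof of Proposition 2

Let $X=SL_d(\mathbb R)/SO(d)$, with its invariant Riemannian distance and base point $o$. Write $|x|=\operatorname{dist}(x,o)$. Let $\mathcal O$ be the set of tuples $(g_a)_{a\le r}$ such that $|g_a^{-1}o|<2$ for all $a$, and such that the open balls of radius $\frac12$ around the points $g_a^{-1}o$ cover the sphere $\{|x|=1\}$. This set is open, and it is nonempty for large $r$.

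Fix $g\in\mathcal O$. If $|x|\ge1$, the geodesic from $o$ to $x$ crosses the unit sphere. Hence, for some $a$,
$$|g_ax|=\operatorname{dist}(x,g_a^{-1}o)<|x|-\tfrac12.$$
The open sets $O_a=\{x:|x|<1\text{ or }|g_ax|<|x|-\frac12\}$ therefore cover $X$. Let $(\chi_a)$ be a continuous partition of unity subordinate to them, and set
$$\varepsilon=\frac1{30r},\qquad p_a=\varepsilon+(1-r\varepsilon)\chi_a.$$

Consider the Markov chain that, from $x_n$, draws the letter $\omega_n=a$ with probability $p_a(x_n)$ and moves to $x_{n+1}=g_ax_n$. It is Feller, and
$$\sum_ap_a(x)e^{|g_ax|}\le\big(e^{-1/2}+r\varepsilon e^2\big)e^{|x|}+e^3\le\tfrac9{10}e^{|x|}+e^3.$$
Its mean occupation measures are thus tight, and it has an invariant probability. Choose an ergodic one, and let $\mathbb P$ be the law of the letters of the corresponding two-sided stationary chain.

Then $\mathbb P$ is ergodic, and every letter has conditional probability at least $\varepsilon$ given the past. Since $A^nx_0=x_n$, we have $|A^no|\le|x_0|+|x_n|$. The sequence $\log\|A^n\|$ is therefore tight, so $\lambda_1=0$. As the exponents sum to zero, they all vanish. ∎

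## 7 Appendix

**Proof of Proposition 1.** Let $G_{\mathbb C}$ be the complexification of $G$. By [10, Theorem 1.1], it contains a free group of rank two in which every non-commuting pair generates a Zariski dense subgroup. This group contains a free group of rank $r$, so $G_{\mathbb C}^r$ contains a strongly dense tuple $g^*$.

Fix non-commuting elements $\eta,\eta'$ of the free group of rank $r$, and fix an integer $D$. Let $R_1,\dots,R_n$ be a basis of the restrictions to $G$ of the real polynomials of degree at most $D$. Since $g^*$ is strongly dense, there are $\xi_1,\dots,\xi_n\in\langle\eta,\eta'\rangle$ such that the regular function
$$\Delta(g)=\det\big(R_i(\xi_j(g))\big)_{i,j\le n}$$
is nonzero at $g^*$.

Every connected component of $G^r$ is Zariski dense in $G_{\mathbb C}^r$. So $\Delta$ is a nonzero real analytic function on each component, and it vanishes only on a Haar null set. When $\Delta(g)\neq0$, every polynomial of degree at most $D$ that vanishes on $\langle\eta(g),\eta'(g)\rangle$ vanishes on $G$. There are only countably many triples $(\eta,\eta',D)$, and the proposition follows. ∎
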